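\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bdelta}{{\boldsymbol\delta}}
\newcommand{\ii}{^{-1}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calT}{\mathcal{T}}
\DeclareMathOperator{\AD}{AvgDist}
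\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Uniform Distortion of Commensurators of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every injective homomorphism from a finite index subgroup of a geometrically rigid hyperbolic group $G$ into $G$ has finite index image and is induced by an isometry of one fixed model geometry of $G$. In particular, commensurators of $G$ are uniform quasi-isometries, as conjectured by Lazarovich, Krishna and Mj.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic group $G$ is \emph{geometrically rigid} if it is one-ended and its boundary $\partial G$ has no cut pair. By work of Paulin \cite{Pau} and Bowditch \cite{Bow}, such a group has finite $\Out(G)$. This paper concerns the \emph{commensurators} of $G$, the isomorphisms between its finite index subgroups. Up to agreement on a finite index subgroup, they form a group $\Comm(G)$.

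The guiding example is the fundamental group of a closed hyperbolic $n$-manifold, $n\ge3$. If the manifold is arithmetic, then $G$ has infinite index in $\Comm(G)$, so finiteness fails. What survives is Mostow Rigidity: all commensurators come from isometries of $\mathbb H^n$, and hence distort the word metric by a bounded amount. Interpreting \cite[0.3.C]{Gro}, Lazarovich, Krishna and Mj proposed that this bound is a general phenomenon.

\begin{conjecture}[{\cite[Conjecture 1.1]{LKM}}]\label{conj}
For each geometrically rigid hyperbolic group $G$ there is $C$ such that, for all commensurators $\phi$ of $G$, some $\phi$-equivariant map $G\to G$ is a $(C,C)$-quasi-isometry.
\end{conjecture}

They proved an averaged version \cite[Theorem A]{LKM}. Suppose that $G$ is also residually finite, that $H$ has finite index in a certain finite index subgroup $\dot G$, and that $\phi:H\to G$ is injective. Then some $\phi$-equivariant map stretches the edges of the Cayley graph by a bounded amount on average.

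\subsubsection*{Uniform distortion of commensurators}
We prove the conjecture in full, and for all injective homomorphisms.

\begin{theoremA}\label{thm A}
Let $G$ be a geometrically rigid hyperbolic group with a word metric. There is a constant $C$ such that for every finite index subgroup $H\le G$ and every injective homomorphism $\phi:H\to G$:
\begin{enumerate}
\item $\phi(H)$ has finite index in $G$;
\item there is a $\phi$-equivariant $(C,C)$-quasi-isometry $\Phi:G\to G$.
\end{enumerate}
\end{theoremA}

Part (1) says that $G$ is \emph{commensurably coHopfian}. Sela \cite{Sel} proved that torsion-free one-ended hyperbolic groups are coHopfian, but Stark and Woodhouse \cite{SW} showed that (1) can fail for them. They conjectured that failure requires a hanging Fuchsian vertex in the JSJ decomposition, and listed the case of a trivial JSJ decomposition as open. Part (1) settles that case, with no quasiconvexity assumption on $\phi(H)$. For Poincar\'e duality groups it is due to Strebel \cite{Str}. Rigidity cannot be dropped from (2) either, as the powers of a Dehn twist show.

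In the setting of \cite[Theorem A]{LKM} we obtain the following. Here $\AD(\phi)$ is the minimum, over $\phi$-equivariant cellular maps $X\to X$, of the average length of the image of an edge of $H\backslash X$.

\begin{corollary}\label{cor graphs}
Let a geometrically rigid hyperbolic group $G$ act freely and cocompactly on a connected graph $X$. There is $C$ such that every $\phi$ as in Theorem \ref{thm A} admits an equivariant cellular map $X\to X$ taking \emph{each} edge to a path of length at most $C$. Moreover, $1/C\le\AD(\phi)\le C$.
\end{corollary}

Thus the average becomes a maximum, and neither $\dot G$ nor residual finiteness is needed. A hyperbolic group that is not residually finite has been announced in \cite{OAa}.

\subsubsection*{A model geometry for the commensurator}
Part (2) follows from an analogue of Mostow Rigidity itself.

\begin{theoremA}\label{thm B}
Let $G$ be a geometrically rigid hyperbolic group. The closure of the image of $\Comm(G)$ in $\Homeo(\partial G)$ is locally compact and contains the image of $G$ as a uniform lattice.

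Moreover, $G$ acts properly, cocompactly and isometrically on a space $\bbX$, either a rank one symmetric space of noncompact type or a connected locally finite graph, such that every $\phi$ as in Theorem \ref{thm A} admits a $\phi$-equivariant isometry of $\bbX$.
\end{theoremA}

\subsubsection*{Negatively curved manifolds and translation lengths}
The next two statements are pointwise forms of \cite[Corollaries 1.2 and 1.5]{LKM}.

\begin{corollary}\label{cor manifolds}
For every closed negatively curved manifold $M$ with $\dim M\ge3$ there is $C$ such that each homotopy equivalence between finite covers of $M$ is homotopic to a $C$-Lipschitz map.
\end{corollary}

\begin{corollary}\label{cor lengths}
With $G$, $C$ and $\phi$ as in Theorem \ref{thm A}, the stable translation length $\ell$ satisfies $\ell(h)/C\le\ell(\phi(h))\le C\ell(h)$ for all $h\in H$.
\end{corollary}

\subsubsection*{Arithmeticity}
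The Hilbert--Smith conjecture asserts that a second countable locally compact group acting faithfully and continuously on a connected $n$-manifold is a Lie group. It is classical for $n=2$ \cite{MZ} and due to Pardon for $n=3$ \cite{Par}. A proof for all $n$ has been announced in \cite{OAb}. We use it only in the following corollary.

\begin{corollary}\label{cor arithmetic}
Let $G$ be a hyperbolic group with $\partial G\cong\mathbb S^n$, $n\ge2$, and assume the Hilbert--Smith conjecture in dimension $n$. If the image of $G$ has infinite index in $\Comm(G)$, then $G$ is, modulo a finite normal subgroup, an arithmetic uniform lattice in a rank one simple Lie group.
\end{corollary}

See \cite{FW,Hao} for results of this kind in which the commensurators are assumed to preserve a metric structure.

\subsubsection*{Outline of the paper and of the proof of Theorem \ref{thm A}}
In Section \ref{sec: three points} we show that the oscillation of a self-map of $\partial G$ is controlled by how often it takes three well separated values. This is an analytic counterpart of the Cheeger inequality of \cite[Theorem B]{LKM}, which bounds Delzant's tracks \cite{Del} by their dead-ends. Rigidity enters through Mackay's annular connectivity of the boundary \cite{Mac}. As in his work, it provides many disjoint paths.

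In Section \ref{sec: average} we apply the inequality to boundary maps, and bound the average distortion of every $\phi$.

In Section \ref{sec: index} we prove part (1). As in Sela's argument, we apply a uniform bound to all iterates of $\phi$. Here the iterates are randomized, in the manner of Monod's randomorphisms \cite{Mon}.

In Section \ref{sec: compactness} we pass from averages to uniform bounds. The double cosets of commensurators define a tight family of probability measures on $\Homeo(\partial G)/G$. A limit of their convolutions is idempotent, and we show that it is the Haar measure of a locally compact group. For compact groups this principle goes back to Kawada and It\^o \cite{KI}. Measures on homeomorphism groups of boundaries are used for rigidity in \cite{BFS}.

Section \ref{sec: proof} completes the proofs of the theorems, and Section \ref{sec: applications} proves the corollaries.

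\subsection*{Setup and notation}

\subsubsection*{The group and the constants}
Fix a geometrically rigid hyperbolic group $G$ and a finite symmetric generating set $S$. We write $d$ for the word metric, $|g|=d(1,g)$, and $\calB_R=\{g:|g|\le R\}$. As in \cite{LKM}, $\bdelta$ is a positive constant that may change at each occurrence. It depends only on $G$ and the choices made in this subsection, and never on $H$ or $\phi$. Further dependence is displayed, as in $\bdelta(\epsilon)$. We write $A\asymp B$ for $A/\bdelta\le B\le\bdelta A$.

\subsubsection*{The boundary}
Let $Z=\partial G$ and $\overline G=G\cup Z$. Fix a small $a>0$ and a metric $\rho\le1$ on $\overline G$ with $\rho(u,v)\asymp e^{-a(u|v)}$ for $u\ne v$, where $(u|v)$ is the Gromov product at $1$; see \cite[Chapter 11]{CDP}. Closed $\rho$-balls are denoted $B(u,r)$. Changing the base point in the Gromov product gives, for $g\in G$, distinct $u,v\in\overline G$, and $\xi,\eta\in Z$,
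\begin{gather}
\rho(g\ii u,g\ii v)\asymp e^{-a\,d(g,[u,v])},\label{eq: visual}\\
\rho(g\xi,g\eta)\asymp\frac{e^{-a|g|}\rho(\xi,\eta)}{\rho(\xi,g\ii)\rho(\eta,g\ii)},\qquad
\rho(g\xi,g)\asymp\frac{e^{-a|g|}}{\rho(\xi,g\ii)}.\label{eq: conformal}
\end{gather}
Let $Q$ be the Hausdorff dimension of $Z$. Since $Z$ is a nontrivial continuum, $Q\ge1$. By \cite{Coo}, the Hausdorff measure $\nu$ on $Z$, normalized to have mass $1$, satisfies
\begin{equation}\label{eq: measure}
\nu(B(\xi,r))\asymp r^Q\quad(\xi\in Z,\ 0<r\le1),\qquad
\frac{dg_*\nu}{d\nu}(\xi)\asymp\Big(\frac{e^{-a|g|}}{\rho(\xi,g)^2}\Big)^Q.
\end{equation}
Integrals over powers of $Z$ are taken with respect to $\nu$ unless another measure is shown.

Fix $p>1$ with $\sum_g e^{-pa|g|}<\infty$, and put
\[\tau(u,v,w)=\min\{\rho(u,v),\rho(v,w),\rho(u,w)\}.\]
If $c$ is a center of the triangle $uvw$, then one of the sides is at distance at least $d(y,c)-\bdelta$ from any given $y\in G$. So \eqref{eq: visual} gives
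\begin{equation}\label{eq: triple sum}
\sum_{y\in G}\tau(y\ii u,y\ii v,y\ii w)^p\le\bdelta\qquad(u,v,w\in\overline G).
\end{equation}
Summing \eqref{eq: visual} also gives
\begin{equation}\label{eq: pair sum}
\sum_{y\in G}\rho(y\ii u,y\ii v)^p\asymp d(u,v)\qquad(u,v\in G).
\end{equation}

\subsubsection*{Virtual embeddings}
A \emph{virtual embedding} is an injective homomorphism $\phi:H\to G$ with $[G:H]<\infty$. We write $\Avg_x$ for the average of a left $H$-invariant function over $x\in H\backslash G$. For a $\phi$-equivariant map $\Phi:G\to G$, set
\[\AD(\Phi)=\Avg_x\frac1{|S|}\sum_{s\in S}d(\Phi(x),\Phi(xs)).\]
By the triangle inequality,
\begin{equation}\label{eq: long edges}
\Avg_x d(\Phi(x),\Phi(xg))\le\bdelta\,|g|\AD(\Phi).
\end{equation}
If $F:G\times G\to[0,\infty]$ satisfies $F(hx,\phi(h)y)=F(x,y)$ for $h\in H$, then
\begin{equation}\label{eq: transport}
\sum_{x\in H\backslash G}\ \sum_{y\in G}F(x,y)=\sum_{y\in\phi(H)\backslash G}\ \sum_{x\in G}F(x,y).
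\end{equation}
Indeed, $H$ acts freely on each factor, so both sides sum $F$ over $H\backslash(G\times G)$.

\section{The three-point inequality}\label{sec: three points}

In this section $f$ is a Borel map from a conull Borel subset of $Z$ to $Z$. For $r>0$ define
\begin{align*}
e(r)&=r^{-2Q}\iint_{\rho(\xi,\eta)\le r}\rho(f\xi,f\eta)^p,\\
t(r)&=r^{-3Q}\iiint_{\diam\{\xi_1,\xi_2,\xi_3\}\le r}\tau(f\xi_1,f\xi_2,f\xi_3)^p.
\end{align*}
Note that $e(r)\le e(1)$ and $t(r)\le t(1)$ for $r\ge1$. A \emph{scale} is a number in $\{1,\frac12,\frac14,\dots\}$, and $\sum_r$ denotes a sum over scales. Put
\[\calE(f)=\sum_r e(r),\qquad\calT(f)=\iiint_{Z^3}\tau(f\xi_1,f\xi_2,f\xi_3)^p.\]
We call $\calE(f)$ the \emph{energy} of $f$. By \eqref{eq: triple sum}, every $f$ satisfies
\begin{equation}\label{eq: T sum}
\sum_{y\in G}\calT(y\ii f)\le\bdelta.
\end{equation}

\subsection{Paths avoiding finite sets}
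Since $Z$ has no cut pair, it has no local cut point \cite{Bow,Swa}. Mackay shows \cite[proof of Corollary 1.2]{Mac} that $Z$ is then linearly connected and annularly linearly connected. That is, there is $K\ge1$ such that:
\begin{itemize}
\item any $\xi,\eta\in Z$ are joined by a path in $Z$ of diameter at most $K\rho(\xi,\eta)$;
\item for $z\in Z$ and $s>0$, any two points of $\{\xi\in Z: s\le\rho(\xi,z)\le2s\}$ are joined by a path in $\{\xi\in Z:s/K\le\rho(\xi,z)\le2Ks\}$.
\end{itemize}

\begin{lemma}\label{lem: avoid}
For each integer $N\ge1$ there is $\kappa_N>0$ with the following property. Let $u,v\in Z$ with $\rho(u,v)\le3r$, and let $P\subseteq Z$ consist of at most $N$ points, each at distance at least $r/N$ from $u$ and $v$. Then $u,v$ are joined by a path in $Z\cap B(u,(3K+1)r)$ at distance at least $\kappa_Nr$ from $P$.
\end{lemma}

\begin{proof}
Write $P=\{z_1,z_2,\dots\}$ and $s_i=(6K^2)^{-i}r/N$. Start with a path of diameter at most $3Kr$. Suppose that the current path is at distance at least $s_{i-1}$ from $z_1,\dots,z_{i-1}$. If it meets $B(z_i,Ks_i)$, take its first and last points at distance $Ks_i$ from $z_i$. Replace the part between them by a path in $\{s_i\le\rho(\cdot,z_i)\le2K^2s_i\}$.

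The new part lies within $3K^2s_i=s_{i-1}/2$ of the old path. So the new path is at distance at least $s_i$ from $z_1,\dots,z_i$. Since $\sum_{i\ge1}s_{i-1}/2\le r$, the lemma holds with $\kappa_N=(6K^2)^{-N}/N$.
\end{proof}

\subsection{Bounding the energy}
If $f$ takes essentially two values along a chain of points, then a single step of the chain carries the entire jump. Having many disjoint chains, we can reproduce each jump many times at a smaller scale.

\begin{lemma}\label{lem: one step}
There are a scale $\theta\le\frac18$ and a power of two $K'$, independent of $f$, such that for every scale $r$,
\[e(r)\le\tfrac12e(8\theta r)+\bdelta\,t(K'r).\]
\end{lemma}

\begin{proof}
Let $N\ge8$ be an integer to be chosen, and take a scale $\theta<\min\{\kappa_N,1/N\}$. Put $s=\theta r$, and let $V$ be a maximal $s$-separated subset of $Z$. The sets $B_v=Z\cap B(v,s)$, $v\in V$, cover $Z$. Join two points of $V$ by an edge if they are at distance at most $3s$. Let $D(u,v)$ be the mean of $\rho(f\xi,f\eta)^p$ over $B_u\times B_v$, and let
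\[w(v)=s^{-2Q}\iint_{B(v,4s)^2}\rho(f\xi,f\eta)^p.\]
By \eqref{eq: measure}, $D(v,v')\le\bdelta w(v)$ when $v,v'$ are equal or adjacent, and
\begin{equation}\label{eq: discrete}
\sum_{v\in V}w(v)\le\bdelta\,e(8s),\qquad e(r)\le\bdelta\,\theta^{2Q}\sum_{\rho(u,v)\le3r}D(u,v).
\end{equation}

Fix distinct $u,v\in V$ with $\rho(u,v)\le3r$, and let $V_u=V\cap B(u,(3K+2)r)$. Call a vertex \emph{near} if it is at distance less than $r/N$ from $u$ or $v$, and \emph{remote} otherwise. No set of at most $N$ remote vertices separates $u$ from $v$ in $V_u$. To see this, sample the path of Lemma \ref{lem: avoid} at steps of size at most $s$, and move each sample to a closest point of $V$.

By Menger's theorem (max-flow min-cut, with capacity $1$ at remote vertices and $N$ at near ones), there are $N$ simple paths from $u$ to $v$ in $V_u$ such that no remote vertex lies on two of them. One of these paths, $u=v_0,\dots,v_m=v$, satisfies
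\begin{equation}\label{eq: light path}
\sum_i w(v_i)\le\frac1N\sum_{z\in V_u}w(z)+\sum_{z\text{ near}}w(z).
\end{equation}

Take points $\xi_i\in B_{v_i}$ in the domain of $f$, and let $b=\max_i\tau(f\xi_0,f\xi_i,f\xi_m)$. We claim that
\begin{equation}\label{eq: jump}
\rho(f\xi_0,f\xi_m)\le\max_i\rho(f\xi_i,f\xi_{i+1})+2b.
\end{equation}
We may assume that the left side exceeds $2b$. Then each $f\xi_i$ is within $b$ of $f\xi_0$ or of $f\xi_m$. If $i$ is the last index with $f\xi_i$ within $b$ of $f\xi_0$, then $i<m$ and $f\xi_{i+1}$ is within $b$ of $f\xi_m$. This proves \eqref{eq: jump}.

Raise \eqref{eq: jump} to the power $p$, bound both maxima by sums, and average over the $\xi_i$. Fix a power of two $K'\ge6K+6$. Since $m\le|V_u|\le\bdelta(\theta)$, we get from \eqref{eq: light path}
\begin{equation}\label{eq: D bound}
D(u,v)\le\frac{\bdelta}{N}\sum_{z\in V_u}w(z)+\bdelta\sum_{z\text{ near}}w(z)+\bdelta(\theta)\,t_u,
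\end{equation}
where $t_u$ is the part of the integral $t(K'r)$ with $\xi_1\in B_u$. The first two constants do not depend on $N$ or $\theta$. The inequality also holds for $u=v$, since $D(u,u)\le\bdelta w(u)$.

Now sum \eqref{eq: D bound} over the pairs $(u,v)$. A given $z$ belongs to $V_u$ for at most $\bdelta\theta^{-2Q}$ pairs, and is near for at most $\bdelta(N\theta)^{-Q}\theta^{-Q}$ pairs. As $Q\ge1$, \eqref{eq: discrete} gives
\[e(r)\le\frac{\bdelta}{N}e(8s)+\bdelta(\theta)\,t(K'r).\]
Choose $N$ so that the first coefficient is at most $\frac12$.
\end{proof}

\begin{lemma}\label{lem: energy}
If $\calE(f)<\infty$, then $\calE(f)\le\bdelta\sum_{g\in G}\calT(fg)$.
\end{lemma}

\begin{proof}
Summing Lemma \ref{lem: one step} over all scales and subtracting $\frac12\calE(f)$, we get
\[\calE(f)\le\bdelta\sum_r t(r)\le\bdelta\iiint\Delta^{-3Q}\,\tau(f\xi_1,f\xi_2,f\xi_3)^p,\]
where $\Delta=\diam\{\xi_1,\xi_2,\xi_3\}$. On the other hand, $\sum_g\calT(fg)$ is the same integral with $\Delta^{-3Q}$ replaced by $\sum_g\prod_i\frac{dg_*\nu}{d\nu}(\xi_i)$. Given a triple, choose $g$ on a ray from $1$ to $\xi_1$ with $e^{-a|g|}\asymp\Delta$. Then $\rho(\xi_i,g)\le\bdelta\Delta$ for each $i$. By \eqref{eq: measure}, this one $g$ contributes at least $\Delta^{-3Q}/\bdelta$.
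\end{proof}

\subsection{Oscillation between thick sets}

\begin{definition}
Let $0<\epsilon\le1$. A Borel set $E\subseteq Z$ is \emph{$\epsilon$-thick} if it carries a probability measure $\sigma$ with $\sigma(A)\le\diam(A)/\epsilon$ for all Borel sets $A$.
\end{definition}

We need two examples. A set $E$ of positive measure is $(\nu(E)/\bdelta)$-thick, by \eqref{eq: measure} and $Q\ge1$. A continuum $E$ of diameter at least $\epsilon$ is $\epsilon$-thick: the distance from a suitable point is a $1$-Lipschitz surjection $E\to[0,\diam E]$, and we let $\sigma$ be a lift of normalized Lebesgue measure.

A point $\xi$ of the domain of $f$ is a \emph{Lebesgue point} if the mean of $\rho(f\xi,f(\cdot))$ over $B(\xi,r)$ tends to $0$ with $r$. Almost every point is a Lebesgue point, since $\nu$ is doubling. For $x,y\in G$, the point $\xi$ is a Lebesgue point of $y\ii fx$ exactly when $x\xi$ is one of $f$, by \eqref{eq: conformal} and \eqref{eq: measure}.

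\begin{definition}
The \emph{oscillation} $\Omega_\epsilon(f)$ is the supremum of
\[\inf\{\rho(f\xi,f\xi'):\xi\in E,\ \xi'\in E'\}\]
over all $\epsilon$-thick sets $E,E'$ of Lebesgue points of $f$. It is $0$ if there are no such sets.
\end{definition}

\begin{lemma}\label{lem: oscillation}
$\sum_{g\in G}\Omega_\epsilon(fg)^p\le\bdelta(\epsilon)\,\calE(f)$.
\end{lemma}

\begin{proof}
Let $U_g=\{\xi\in Z:\rho(\xi,g\ii)\ge\epsilon/4\}$. By \eqref{eq: conformal}, there is a scale $r=r(g)$ with
\[e^{-a|g|}\le r\le\bdelta(\epsilon)e^{-a|g|}\qquad\text{and}\qquad gU_g\subseteq B(g,r).\]
Let $e_g(s)$ be the part of the integral $e(s)$ with both points in $B(g,2r(g))$.

Let $E$ be an $\epsilon$-thick set of Lebesgue points of $fg$, with measure $\sigma$. Then $\sigma(U_g)\ge\frac12$. Condition $\sigma$ on $U_g$ and push it forward by $g$. This gives a random point $\zeta\in gE\cap B(g,r)$, which is a Lebesgue point of $f$. By \eqref{eq: conformal}, $\bbP(\zeta\in A)\le\bdelta(\epsilon)\diam(A)/r$ for all Borel $A$.

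Given $\zeta$, choose independent points $\xi_n$, $n\ge0$, with $\xi_n$ distributed by normalized $\nu$ on $B(\zeta,2^{-n}r)$. The points $\xi_n,\xi_{n+1}$ lie in $B(g,2r)$, at distance at most $2^{1-n}r$. Their joint law has density at most $\bdelta(\epsilon)2^{-n}(2^{-n}r)^{-2Q}$ with respect to $\nu^2$. Therefore
\[\bbE\,\rho(f\xi_n,f\xi_{n+1})^p\le\bdelta(\epsilon)\,2^{-n}e_g(2^{1-n}r).\]
Also $\bbE\,\rho(f\xi_n,f\zeta)^p\to0$, by bounded convergence.

For a second such set $E'$, construct $\zeta',\xi'_n$ in the same way and independently. Then $\bbE\,\rho(f\xi_0,f\xi_0')^p\le\bdelta\,e_g(4r)$. Estimating $\rho(f\zeta,f\zeta')$ by the triangle inequality in $L^p$, we obtain
\begin{equation}\label{eq: hardy}
\Omega_\epsilon(fg)\le\bdelta(\epsilon)\sum_{n\ge-2}2^{-n/p}\,e_g(2^{-n}r(g))^{1/p}.
\end{equation}

Fix $\xi\in Z$ and a scale $r$. If $r(g)=r$ and $\xi\in B(g,2r)$, then $g$ is within $\bdelta(\epsilon)$ of the point at time $-\frac1a\log r$ on a fixed ray from $1$ to $\xi$. So there are at most $\bdelta(\epsilon)$ such $g$. It follows that $\sum_g e_g(2^{-n}r(g))\le\bdelta(\epsilon)\calE(f)$ for each $n\ge-2$. Now apply Minkowski's inequality in $\ell^p(G)$ to \eqref{eq: hardy}.
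\end{proof}

\subsection*{Summary of Section \ref{sec: three points}}
Lemmas \ref{lem: energy} and \ref{lem: oscillation} give the three-point inequality.

\begin{proposition}\label{prop: three points}
If $\calE(f)<\infty$, then
\[\sum_{x\in G}\Omega_\epsilon(fx)^p\le\bdelta(\epsilon)\sum_{x\in G}\calT(fx).\]
\end{proposition}

\section{Average distortion}\label{sec: average}

Fix a virtual embedding $\phi:H\to G$.

\subsection{Boundary maps}
We do not yet know that $\phi(H)$ is quasiconvex, so its boundary map will only be measurable. The construction is the trace argument of Bourdon and Pajot \cite{BP}.

\begin{lemma}\label{lem: boundary map}
There is a $\phi$-equivariant Borel map $f=\partial\phi$ from an $H$-invariant conull subset of $Z$ to $Z$, with $\calE(f)<\infty$. If $\phi(H)$ has finite index, then $f$ is the boundary homeomorphism of $\phi$.
\end{lemma}

\begin{proof}
Let $\Theta:G\to G$ be any $\phi$-equivariant map. It is Lipschitz, and its fibers have at most $[G:H]$ points. Choose geodesic rays $\gamma_\xi$ from $1$ to $\xi$, Borel in $\xi$, and put $f_n(\xi)=\Theta(\gamma_\xi(n))$. Let $f=\lim f_n$ wherever the limit exists. Since $\Theta$ is proper and Lipschitz, the limit lies in $Z$, and neither its existence nor its value changes if $\gamma_\xi$ is replaced by an asymptotic ray. So the domain of $f$ is $H$-invariant and $f$ is equivariant. If $\phi(H)$ has finite index, then $\Theta$ is a quasi-isometry and $f$ is its boundary map.

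Choose $R\ge1$ such that $\rho(\xi,\eta)\le e^{-an}$ implies $d(\gamma_\xi(n),\gamma_\eta(n))\le R$. Let $o(x)$ be the $\rho$-diameter of $\Theta(x\calB_R)$. It is at most a constant, depending on $\Theta$, times $e^{-a|\Theta(x)|}$. So the sequence $\alpha_n=(\sum_{|x|=n}o(x)^p)^{1/p}$ belongs to $\ell^p$.

Put $q=e^{-aQ/p}<1$. Since $\nu\{\xi:\gamma_\xi(n)=x\}\le\bdelta e^{-aQn}$, we have $\|\rho(f_n,f_{n+1})\|_p\le\bdelta q^n\alpha_n$. Hence $f$ is defined almost everywhere, and $\|\rho(f,f_n)\|_p\le\bdelta\sum_{m\ge n}q^m\alpha_m$. For the map $f_n$, the quantity $e(r)$ at $r=e^{-an}$ is at most $\bdelta\alpha_n^p$. So for $f$, at the same $r$,
\[e(r)^{1/p}\le\bdelta\alpha_n+\bdelta q^{-n}\|\rho(f,f_n)\|_p\le\bdelta\sum_{m\ge0}q^m\alpha_{n+m}.\]
The right side is in $\ell^p$ as a function of $n$. Comparing each scale with the least number $e^{-an}$ above it gives $\calE(f)<\infty$.
\end{proof}

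Define $W_\epsilon(f)=\sum_{y\in G}\Omega_\epsilon(y\ii f)^p$. This sum runs over the target, while the sum in Proposition \ref{prop: three points} runs over the domain. Equivariance lets us exchange the two.

\begin{proposition}\label{prop: W}
For $f=\partial\phi$ we have $\Avg_xW_\epsilon(fx)\le\bdelta(\epsilon)$.
\end{proposition}

\begin{proof}
Each $y\ii f$ has finite energy, because $y\ii$ is Lipschitz on $Z$. By \eqref{eq: transport} and Proposition \ref{prop: three points},
\begin{align*}
\sum_{x\in H\backslash G}W_\epsilon(fx)&=\sum_{y\in\phi(H)\backslash G}\ \sum_{x\in G}\Omega_\epsilon(y\ii fx)^p\\
&\le\bdelta(\epsilon)\sum_{y\in\phi(H)\backslash G}\ \sum_{x\in G}\calT(y\ii fx)
=\bdelta(\epsilon)\sum_{x\in H\backslash G}\ \sum_{y\in G}\calT(y\ii fx).
\end{align*}
By \eqref{eq: T sum}, this is at most $\bdelta(\epsilon)[G:H]$.
\end{proof}

\subsection{Centers}

\begin{definition}
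A point $y\in G$ is an \emph{$\epsilon$-center} of $f$ if, for every closed $A\subseteq Z$ of diameter at most $\epsilon$, there is an $\epsilon$-thick set $E$ of Lebesgue points of $f$ with $y\ii f(E)\cap A=\emptyset$. The set of $\epsilon$-centers is denoted $\calC_\epsilon(f)$.
\end{definition}

\begin{lemma}\label{lem: centers}
For any $f$ as in Section \ref{sec: three points}, the cardinality and the $d$-diameter of $\calC_\epsilon(f)$ are at most $\bdelta(\epsilon)(1+W_\epsilon(f))$.
\end{lemma}

\begin{proof}
Let $y_0,y_1$ be centers, and let $y\in[y_0,y_1]$ be a vertex at distance at least $R$ from both. Put $g_i=y\ii y_i$. Let $E_i$ be the thick set provided by the center $y_i$ for $A=Z\cap B(g_i\ii,\epsilon/2)$. By \eqref{eq: conformal},
\[y\ii f(E_i)=g_i\big(y_i\ii f(E_i)\big)\subseteq B(g_i,\bdelta e^{-aR}/\epsilon).\]
Since $(g_0|g_1)=0$, we have $\rho(g_0,g_1)\ge1/\bdelta$. So for a suitable integer $R=\bdelta(\epsilon)$ we get $\Omega_\epsilon(y\ii f)\ge1/\bdelta$.

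At most $\bdelta W_\epsilon(f)$ points $y$ satisfy this inequality, which bounds $d(y_0,y_1)$. If $\calC_\epsilon(f)$ has diameter at most $4R$, its cardinality is at most $\bdelta(\epsilon)$. Otherwise each center is at distance at least $2R$ from another one, and so lies within $R$ of such a point $y$. This bounds the cardinality.
\end{proof}

\begin{lemma}\label{lem: balanced}
There is $\epsilon_0>0$ such that for each non-atomic probability measure $\mu$ on $Z$, some $y\in G$ satisfies $\mu(yA)\le\frac34$ for all closed $A\subseteq Z$ of diameter at most $\epsilon_0$.
\end{lemma}

\begin{proof}
Let $\beta(y,\zeta)=a|y|+2\log\rho(y,\zeta)$. Up to bounded error this is $a$ times a Busemann function, so $|\beta(y,\zeta)|\le a|y|+\bdelta$ and
\[|\beta(yg,\zeta)-\beta(y,\zeta)-\beta(g,y\ii\zeta)|\le\bdelta.\]
Put $b(y)=\int\beta(y,\zeta)\,d\mu(\zeta)$. As $\mu$ has no atoms, all balls of some fixed radius have measure at most $\frac14$. Hence $b(y)-a|y|/2$ is bounded below, and $b$ attains its minimum at some $y$.

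Suppose that $\mu(yA)>\frac34$ and $\diam A\le\epsilon_0$. Choose $g$ on a ray from $1$ to a point of $A$, with $e^{-a|g|}\asymp\epsilon_0$. Then $\beta(g,\cdot)\le-a|g|+\bdelta$ on $A$, so $b(yg)\le b(y)-a|g|/2+\bdelta$. For small $\epsilon_0$ this contradicts minimality.
\end{proof}

\subsection{Equivariant maps}

\begin{proposition}\label{prop: average}
Every virtual embedding $\phi$ admits an equivariant map $\Phi:G\to G$ with $\AD(\Phi)\le\bdelta$.
\end{proposition}

\begin{proof}
Let $f=\partial\phi$. We first show that $f_*\nu$ has no atoms. Suppose that $E=f\ii(\zeta)$ has positive measure. The group $\phi(H)$ is not virtually cyclic, so it does not fix $\zeta$, and $E$ is not conull. Thus there is a set $E'$ of positive measure whose image is at positive distance from $\zeta$. After discarding null sets, $E$ and $E'$ are $\epsilon$-thick sets of Lebesgue points for some $\epsilon$. By \eqref{eq: visual}, $\Omega_\epsilon(y\ii f)\ge1/\bdelta$ for all $y$ far enough along a ray to $\zeta$. So $W_\epsilon(f)=\infty$, contrary to Proposition \ref{prop: W}.

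For $x$ in a transversal of $H\backslash G$, let $\Phi(x)$ be the point given by Lemma \ref{lem: balanced} for $(fx)_*\nu$, and extend equivariantly. For all $x\in G$ and all closed $A$ with $\diam A\le\epsilon_0$, we have
\[\nu\{\xi:\Phi(x)\ii f(x\xi)\notin A\}\ge\tfrac14.\]
Apply this to $xs$, where $s\in S$, and translate the resulting set by $s$. By \eqref{eq: measure},
\[\nu\{\xi:\Phi(xs)\ii f(x\xi)\notin A\}\ge1/\bdelta.\]
So both $\Phi(x)$ and $\Phi(xs)$ lie in $\calC_\epsilon(fx)$, for some $\epsilon=1/\bdelta$. Lemma \ref{lem: centers} and Proposition \ref{prop: W} finish the proof.
\end{proof}

\section{The image has finite index}\label{sec: index}

The goal of this section is to deduce Theorem \ref{thm A}(1) from Proposition \ref{prop: average}. We first show that maps of bounded average distortion are, on average, coarsely unique and boundedly finite-to-one.

\subsection{Maps of bounded average distortion}

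\begin{lemma}\label{lem: unique}
If $\Phi,\Psi:G\to G$ are equivariant for the same virtual embedding, then
\[\Avg_x d(\Phi(x),\Psi(x))\le\bdelta\big(\AD(\Phi)+\AD(\Psi)\big).\]
\end{lemma}

\begin{proof}
Let $u_y(x)=\rho(y\ii\Phi(x),y\ii\Psi(x))$. By \eqref{eq: pair sum} and \eqref{eq: transport},
\[\sum_{y\in\phi(H)\backslash G}\|u_y\|_p^p\asymp\sum_{x\in H\backslash G}d(\Phi(x),\Psi(x))<\infty.\]
Since $G$ is non-amenable, every $u\in\ell^p(G)$ satisfies $\|u\|_p^p\le\bdelta\sum_{x\in G,s\in S}|u(x)-u(xs)|^p$. Moreover,
\[|u_y(x)-u_y(xs)|\le\rho(y\ii\Phi(x),y\ii\Phi(xs))+\rho(y\ii\Psi(x),y\ii\Psi(xs)).\]
Sum the $p$-th powers, and use \eqref{eq: transport} and \eqref{eq: pair sum} again.
\end{proof}

The proof of the next lemma is modeled on Adams' argument excluding normal amenable subrelations \cite{Ada}.

\begin{lemma}\label{lem: fibers}
For all $C,\eta>0$ there is $M$ with the following property. If $\Phi$ is equivariant for a virtual embedding $H\to G$ and $\AD(\Phi)\le C$, then the proportion of $x\in H\backslash G$ with $|\Phi\ii(\Phi(x))|>M$ is at most $\eta$.
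\end{lemma}

\begin{proof}
Suppose that $\phi_n:H_n\to G$ and $\Phi_n$ violate this for $M=n$. Since $\phi_n$ is injective, there is a map $\Psi_n:G\to G$ with $\Psi_n(\phi_n(h)y)=h\Psi_n(y)$. To $x\in H_n\backslash G$ associate the pair of maps
\[u(z)=\Phi_n(x)\ii\Phi_n(xz),\qquad v(z)=x\ii\Psi_n(\Phi_n(x)z).\]
Let $P_n$ be the law of $(u,v)$ in $\{u\in G^G:u(1)=1\}\times\overline G{}^G$, for uniform $x$. Replacing $x$ by $xg$ shows that $P_n$ is invariant under the continuous transformation
\[(u,v)\mapsto\big(u(g)\ii u(g\,\cdot),\ g\ii v(u(g)\,\cdot)\big),\]
which replaces the set $v(G)$ by $g\ii v(G)$. By \eqref{eq: long edges}, the $P_n$ are tight. Pass to a subsequence with weak limit $P$, which is again invariant.

For finite $F\subseteq G$, let $\tau_F(v)=\sum_{z_1,z_2,z_3\in F}\tau(v(z_1),v(z_2),v(z_3))^p$. This is a continuous function. By \eqref{eq: triple sum}, its sum over all $x$ in one fiber of $\Phi_n$ is at most $\bdelta|F|^3$. The fibers inject into $H_n\backslash G$, and their images partition it. So the mean of $\tau_F$ over the $x$ whose fiber has more than $n$ points is at most $\bdelta|F|^3/n$.

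It follows that $P(\tau_F\le c)\ge\eta$ for all $F$ and all $c>0$. Hence the invariant event $\{|v(G)|\le2\}$ has $P$-measure at least $\eta$. Integrating the counting measure of $v(G)$ over this event gives a nonzero finite $G$-invariant measure on $\overline G$. A non-elementary hyperbolic group admits no such measure.
\end{proof}

\subsection{Random iterates}

\begin{proposition}\label{prop: index}
The image of a virtual embedding has finite index.
\end{proposition}

The idea is as follows. The images of the iterates of $\phi$ are coarsely nested, and they pass near a common point. If the index were infinite, then each iterate would lose most of the preceding image near that point. A ball of fixed radius cannot accommodate this arbitrarily many times.

\begin{proof}
Suppose that $\phi:H\to G$ has image of infinite index. By sending coset representatives of $H$ to distinct cosets of $\phi(H)$, we obtain $\phi$-equivariant maps $\Theta_1,\Theta_2,\dots:G\to G$ such that $(j,x)\mapsto\Theta_j(x)$ is injective. Each $\Theta_j$ is Lipschitz.

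\smallskip\noindent\textbf{The random maps.}
Let $H_0=G$, and let $H_l$ be the normal core in $G$ of $\phi\ii(H_{l-1})$. These subgroups have finite index. Fix integers $J,m\ge1$ and put $n=2^m+2$. Choose independent random variables $j,g_1,\dots,g_n$, with $j$ uniform in $\{1,\dots,J\}$ and $g_l$ uniform in a transversal of $H_l$.

Define $\phi_l:H_l\to H_{l-1}$ by $\phi_l(h)=\phi(g_lhg_l\ii)$. For $0\le k<l\le n$ let
\[\psi_{kl}=\phi_{k+1}\circ\dots\circ\phi_{l-1}\circ\phi|_{H_l}:H_l\to H_k.\]
By Proposition \ref{prop: average}, there is a $\psi_{kl}$-equivariant map $\Psi_{kl}$ with $\AD(\Psi_{kl})\le\bdelta$. We choose it as a function of $g_{k+1},\dots,g_{l-1}$. Put
\[\Phi_{kl}(x)=\Psi_{kl}(g_lx),\qquad\Phi_{kk}=\mathrm{id}.\]
Then $\Phi_{kl}$ is equivariant for $\phi_{k+1}\circ\dots\circ\phi_l$.

If a random point $x$ is a function of the variables other than $g_l$, then $g_lx$ is uniform modulo $H_l$, conditionally on those variables. So by \eqref{eq: long edges}, two such points $x,x'$ satisfy
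\begin{equation}\label{eq: random Lipschitz}
\bbE\,d(\Phi_{kl}(x),\Phi_{kl}(x'))\le\bdelta\,\bbE\,d(x,x').
\end{equation}
In particular, $\bbE\AD(\Phi_{kl}\Psi_{li})\le\bdelta$ for $k<l<i$. Both $\Phi_{kl}\Psi_{li}$ and $\Psi_{ki}$ are $\psi_{ki}$-equivariant, and neither depends on $g_i$. By Lemma \ref{lem: unique}, if $x$ is a function of the variables other than $g_i$, then
\begin{equation}\label{eq: random composition}
\bbE\,d(\Phi_{kl}\Phi_{li}(x),\Phi_{ki}(x))\le\bdelta\qquad(k\le l\le i).
\end{equation}
Let $R$ be ten times the constant in \eqref{eq: random composition}. Let $M$ be given by Lemma \ref{lem: fibers} for $\eta=0.1$ and the constant of Proposition \ref{prop: average}. Neither depends on $J$ or $m$, so we may take $J\ge10M^2|\calB_R|^2$.

Set $x_l=\Phi_{ln}(1)$ for $0\le l\le n$. For $1\le l\le2^m$ set
\[z_l=\Theta_j(g_{l+1}x_{l+1}),\qquad q_l=\Phi_{0l}(z_l),\qquad A_l=\Psi_{0l}(G)\,\calB_R.\]
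Thus $A_l$ is the $R$-neighborhood of the image of $\Phi_{0l}$. The points $x_l$ and $z_l$ do not depend on $g_1,\dots,g_l$.

\begin{claim*}
There is $D$, independent of $m$, such that for $1\le k,l\le2^m$:
\begin{enumerate}
\item[(a)] $\bbP(d(q_l,x_0)\le D)\ge0.9$;
\item[(b)] $\bbP(q_l\in A_k)\ge0.9$ if $k\le l$;
\item[(c)] $\bbP(q_l\in A_k)\le0.4$ if $k>l$.
\end{enumerate}
\end{claim*}

\begin{proof}[Proof of claim]
(a) The points $q_l$ and $x_0$ are the values at $g_n$ of the maps $\Phi_{0l}\Theta_jg_{l+1}\Psi_{l+1,n}$ and $\Psi_{0n}$. Both maps are $\psi_{0n}$-equivariant, and neither depends on $g_n$. By \eqref{eq: random Lipschitz}, the expected average distortion of the first is bounded in terms of the Lipschitz constants of $\Theta_1,\dots,\Theta_J$. Apply Lemma \ref{lem: unique} and Markov's inequality.

(b) By \eqref{eq: random composition}, $\bbE\,d(q_l,\Phi_{0k}\Phi_{kl}(z_l))\le R/10$.

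(c) Let $U=g_{l+1}\Psi_{l+1,k}$ if $k>l+1$, and $U=\mathrm{id}$ if $k=l+1$. Put $x=g_kx_k$, so that $U(x)=g_{l+1}\Phi_{l+1,k}(x_k)$. Write $g_{l+1}x_{l+1}=U(x)b$. Then
\[q_l=\Phi_{0l}\big(\Theta_j(U(x)b)\big).\]
Call a triple $(x',b',j')\in G\times G\times\{1,\dots,J\}$ \emph{good} if
\begin{itemize}
\item $|b'|\le R$,
\item the fiber of $U$ through $x'$ has at most $M$ points, and
\item the fiber of $\Phi_{0l}$ through $\Theta_{j'}(U(x')b')$ has at most $M$ points.
\end{itemize}
For the triple $(x,b,j)$, each condition fails with probability at most $0.1$. For the first, use $|b|=d(\Phi_{l+1,k}\Phi_{kn}(1),\Phi_{l+1,n}(1))$ and \eqref{eq: random composition}. For the other two, use Lemma \ref{lem: fibers}, averaging over $g_k$ and over $g_l$ respectively.

Now condition on $g_1,\dots,g_{k-1}$. This determines $U$, $\Phi_{0l}$, $\psi_{0k}$ and $A_k$, and leaves $(H_kx,j)$ uniform among $J[G:H_k]$ values. The group $H_k$ acts on good triples through the first coordinate, and the map
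\[(x',b',j')\mapsto\Phi_{0l}\big(\Theta_{j'}(U(x')b')\big)\]
is $\psi_{0k}$-equivariant. It is at most $M^2|\calB_R|$-to-one on good triples. Indeed, its value leaves at most $M$ choices for $\Theta_{j'}(U(x')b')$, which determines $j'$ and $U(x')b'$. There are then at most $|\calB_R|$ choices for $b'$, and at most $M$ for $x'$.

The set $A_k$ is a union of at most $|\calB_R|[G:H_k]$ orbits of $\psi_{0k}(H_k)$. So at most $M^2|\calB_R|^2[G:H_k]$ orbits of good triples map into $A_k$. Therefore
\[\bbP(q_l\in A_k)\le0.3+M^2|\calB_R|^2/J\le0.4.\qedhere\]
\end{proof}

\noindent\textbf{The contradiction.}
We finish with a finite form of Grothendieck's double limit argument. In the Hilbert space of random vectors in $\ell^2(\calB_D)$, let $\alpha_k$ and $\beta_l$ be the indicators of $\calB_D\cap x_0\ii A_k$ and $\calB_D\cap\{x_0\ii q_l\}$. Then $\|\alpha_k\|^2\le|\calB_D|$ and $\|\beta_l\|\le1$. By the claim, $\langle\alpha_k,\beta_l\rangle\ge0.8$ for $k\le l$, and $\langle\alpha_k,\beta_l\rangle\le0.4$ for $k>l$.

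For a dyadic block $I\subseteq\{1,\dots,2^m\}$, let $\alpha_I$ be the mean of the $\alpha_k$ with $k\in I$. If $I$ has halves $I^-<I^+$, pairing with $\beta_{\max I^-}$ shows that $\|\alpha_{I^-}-\alpha_{I^+}\|\ge0.4$. By the parallelogram law,
\[\tfrac12\big(\|\alpha_{I^-}\|^2+\|\alpha_{I^+}\|^2\big)\ge\|\alpha_I\|^2+0.04.\]
Halving $m$ times gives $|\calB_D|\ge0.04\,m$. This is false for large $m$.
\end{proof}

\section{Local compactness}\label{sec: compactness}

In this section we assume that $G$ acts faithfully on $Z$. Let $\calH=\Homeo(Z)$, a Polish group under uniform convergence. Let $T$ be the space of ordered triples of distinct points of $Z$. Recall that $G$ acts properly and cocompactly on $T$. In particular $G$ is discrete in $\calH$, and $\calH/G$ is a Polish space.

Let $\Lambda$ be the commensurator of $G$ in $\calH$. Conjugation by $\lambda\in\Lambda$ is a virtual embedding $\phi$ of $H=G\cap\lambda\ii G\lambda$, with finite index image. We have $\partial\phi=\lambda$, since these homeomorphisms agree on the dense set of attracting fixed points of elements of $H$. It follows that $\Lambda$ is countable. The double coset $G\lambda G$ is the disjoint union of the cosets $G\lambda x$, $x\in H\backslash G$.

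\subsection{Tightness of double cosets}
For $h\in\calH$ and a relatively compact set $B\subseteq T$, put
\[Y_B(h)=\{y\in G:hB\cap yB\ne\emptyset\}.\]
Its cardinality and $d$-diameter depend only on $Gh$.

\begin{lemma}\label{lem: Y}
For every $\lambda\in\Lambda$, the averages of $|Y_B(h)|$ and $\diam Y_B(h)$ over $Gh\in G\backslash G\lambda G$ are at most $\bdelta(B)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: centers} and Proposition \ref{prop: W}, it suffices to find $\epsilon=\epsilon(B)$ with $Y_B(h)\subseteq\calC_\epsilon(h)$. Choose $s>0$ so that all triples in $B$ are $s$-separated. Take $N\ge2/s$ and $\epsilon<\min\{s,\kappa_N\}$.

Let $y\in Y_B(h)$, so that $y\ii h$ takes some $s$-separated triple to another one. Let $A\subseteq Z$ have diameter at most $\epsilon$, and take $\zeta\in Z$ with $A\subseteq B(\zeta,\epsilon)$. Two points of the image triple are at distance at least $s/2$ from $\zeta$. By Lemma \ref{lem: avoid} with $r=1$, they are joined by a path missing $A$. The preimage of this path under $y\ii h$ is a continuum of diameter at least $s$, so it is $\epsilon$-thick. All its points are Lebesgue points, since $h$ is continuous.
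\end{proof}

\begin{lemma}\label{lem: equicontinuous}
If $\calF\subseteq\calH$ is equicontinuous, then $\sup_{h\in\calH}|Gh\cap\calF|<\infty$.
\end{lemma}

\begin{proof}
The closure of $\calF$ in $C(Z,Z)$ is compact and consists of surjections. The function $\calT$ is continuous on $C(Z,Z)$. It is positive on surjections, because $\nu$ has full support. So $\calT$ is bounded away from zero on $\calF$, and \eqref{eq: T sum} gives the bound.
\end{proof}

Let $m_\lambda$ be the uniform probability measure on the finite set $G\lambda G/G\subseteq\calH/G$.

\begin{proposition}\label{prop: tight}
The family $\{m_\lambda:\lambda\in\Lambda\}$ is tight.
\end{proposition}

\begin{proof}
Exhaust $T$ by open relatively compact sets $B_1\subseteq B_2\subseteq\cdots$ with $GB_1=T$. Let $\eta>0$. By Lemma \ref{lem: Y} and Markov's inequality with errors $2^{-i}\eta$, there are numbers $R_i$ with the following property. For each $\lambda$, a proportion at least $1-\eta$ of the cosets $Gh\subseteq G\lambda G$ satisfy $\diam Y_{B_i}(h)\le R_i$ for all $i$.

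In such a coset choose $h$ with $1\in Y_{B_1}(h)$. Then
\begin{equation}\label{eq: proper}
hB_i\subseteq\calB_{R_i}B_i\quad\text{for all }i.
\end{equation}
For small $s$, two points at distance at least $s$ belong to an $s$-separated triple, and all such triples lie in one $B_i$. So \eqref{eq: proper} bounds the distance between their images from below, independently of $h$. Thus the inverses of the homeomorphisms satisfying \eqref{eq: proper} form an equicontinuous family $\calF_\eta$. Applying this to $\lambda$ and to $\lambda\ii$, we have:
\begin{enumerate}
\item[(i)] $\calF_\eta\ii$ meets at least $(1-\eta)n_-$ of the $n_-$ cosets in $G\backslash G\lambda G$;
\item[(ii)] $\calF_\eta$ meets at least $(1-\eta)n_+$ of the $n_+$ cosets in $G\lambda G/G$.
\end{enumerate}
By Lemma \ref{lem: equicontinuous}, $M_\eta=\sup_h|Gh\cap\calF_\eta|$ is finite. By (ii), $n_+\le2M_{1/2}n_-$. Replacing $\lambda$ by $\lambda\ii$ gives $n_-\le2M_{1/2}n_+$.

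Put $\eta'=\eta/(2M_{1/2}M_\eta)$ and $\calK=\calF_\eta\cap G\calF_{\eta'}\ii$. By (i), at most $M_\eta\eta'n_-\le\eta n_+$ elements of $G\lambda G\cap\calF_\eta$ lie outside $\calK$. By (ii), it follows that $m_\lambda(\calK G/G)\ge1-2\eta$.

It remains to see that $\calK$ is relatively compact in $\calH$. Write $h\in\calK$ as $gk\ii$, with $g\in G$ and $k\in\calF_{\eta'}$. Then $g=hk$ lies in $G\cap\calF_\eta\calF_{\eta'}$, which is finite by Lemma \ref{lem: equicontinuous}. Since $h\ii=kg\ii$, both $\calK$ and $\calK\ii$ are equicontinuous. The Arzel\`a--Ascoli theorem applies.
\end{proof}

\subsection{Constructing a Haar measure}

\begin{lemma}\label{lem: invariant measure}
There is a closed subgroup $L\le\calH$ containing $\Lambda$ such that $L/G$ carries an $L$-invariant probability measure $m$. Moreover, $m$ is a weak limit of countable convex combinations of the $m_\lambda$.
\end{lemma}

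\begin{proof}
For $G$-invariant probability measures $\mu,\mu'$ on $\calH/G$, define
\[\mu*\mu'=\int_{\calH/G}h_*\mu'\,d\mu(hG).\]
This is an associative product on such measures. It is weakly continuous in each variable separately, by dominated convergence.

Let $\omega$ be a convex combination of all the $m_\lambda$, with positive coefficients. The averages $\omega_n=\frac1n\sum_{i=1}^n\omega^{*i}$ are $G$-invariant probability measures on $\Lambda/G$, so they are convex combinations of the $m_\lambda$. By Proposition \ref{prop: tight} and Prokhorov's theorem, a subsequence converges to a $G$-invariant probability measure $m$. Since $\|\omega*\omega_n-\omega_n\|\le2/n$, we have $\omega*m=m$. Hence $\omega_n*m=m$, and in the limit $m*m=m$.

Let $L=\{h\in\calH:h_*m=m\}$, a closed subgroup containing $G$. For a bounded continuous function $u$ on $\calH/G$, put $Pu(hG)=\int u\,d(h_*m)$. This function is bounded and continuous. From $m*m=m$ we get $P^2=P$ and $\int Pu\,dm=\int u\,dm$. So $w=Pu$ satisfies
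\[\iint\big(w(x)-w(hG)\big)^2\,d(h_*m)(x)\,dm(hG)=\int\big(P(w^2)-2wPw+w^2\big)\,dm=0.\]
Thus for $m$-almost every $hG$, the function $Pu$ equals $Pu(hG)$ on $\supp(h_*m)$. Fix one $h$ for which this holds for a countable family of functions $u$ that separates probability measures. If $kG\in\supp m$, then $hkG\in\supp(h_*m)$, so $(hk)_*m=h_*m$ and $k\in L$. Hence $\supp m\subseteq L/G$.

Finally, let $\lambda\in\Lambda$. Then $m=\omega*m\ge\omega(\{\lambda G\})\,\lambda_*m$, so $\lambda\supp m\subseteq L/G$. It follows that $\lambda\in L$.
\end{proof}

\begin{proposition}\label{prop: lattice}
The group $L$ is locally compact, and $G$ is a uniform lattice in it.
\end{proposition}

\begin{proof}
The formula $\widetilde m(A)=\int|A\cap hG|\,dm(hG)$ defines a nonzero left-invariant Borel measure on the Polish group $L$. Local compactness now follows by Weil's classical argument. Take an open neighborhood $U$ of $1$ in $L$ with $U\ii U\cap G=\{1\}$. Then $0<\widetilde m(U)\le1$. Choose a compact $C\subseteq U$ with $\widetilde m(C)>\frac12\widetilde m(U)$. For $h\in L$ close to $1$ we have $hC\subseteq U$, so $hC$ meets $C$. Thus $CC\ii$ is a compact neighborhood of $1$.

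For an open relatively compact set $B\subseteq T$, consider the open set $O_B=\{h\in\calH:hB\cap B\ne\emptyset\}$. The function
\[hG\mapsto|O_B\cap hG|=|Y_B(h\ii)|\]
is lower semicontinuous. By Lemma \ref{lem: Y}, its integral against every $m_\lambda$ is at most $\bdelta(B)$. The bound passes to $m$, so $\widetilde m(L\cap O_B)<\infty$.

Choose $B$ with $GB=T$, and a compact symmetric neighborhood $V$ of $1$ in $L$. Let $B'=VB$. Then $(L\cap O_B)V\subseteq L\cap O_{B'}$, which has finite measure. So a maximal disjoint family of translates $h_iV$ with $h_i\in L\cap O_B$ is finite, and the sets $h_iV^2$ cover $L\cap O_B$. Hence $L\cap O_B$ is relatively compact. Since $GB=T$, we have $L=G(L\cap O_B)$.
\end{proof}

\section{Proof of Theorems \ref{thm A} and \ref{thm B}}\label{sec: proof}

We use the following consequence of the solution of Hilbert's fifth problem.

\begin{theorem}[{\cite[Proposition 5.10]{CCMT}; see also \cite{MMS}}]\label{thm: structure}
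A non-amenable hyperbolic locally compact group with no nontrivial compact normal subgroup is either totally disconnected, or a virtually connected adjoint simple Lie group of rank one.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm B}]
The action of $G$ on $Z$ has finite kernel. Its image $\Gamma\le\calH$ is therefore a geometrically rigid hyperbolic group with boundary $Z$. Apply Section \ref{sec: compactness} to $\Gamma$, obtaining $\Gamma\le\Lambda\le L$.

Let $\phi:H\to G$ be a virtual embedding. By Proposition \ref{prop: index}, it is a commensurator. So $\partial\phi$ is a homeomorphism, and it conjugates the image of each $h\in H$ in $\Gamma$ to the image of $\phi(h)$. Thus $\partial\phi\in\Lambda$. The closure of the image of $\Comm(G)$ is then a closed subgroup of $L$ containing $\Gamma$, and the first assertion follows from Proposition \ref{prop: lattice}.

Since $\Gamma$ is a uniform lattice in $L$, the group $L$ is compactly generated, hyperbolic and non-amenable. It has no nontrivial compact normal subgroup. Indeed, suppose that $k\in L$ and $k\xi\ne\xi$. Choose $g_n\in\Gamma$ with $g_n\to\xi$ and $g_n\ii\to\xi'$. Then $g_n\ii kg_n\eta\to\xi'$ for every $\eta\ne\xi'$, so the conjugacy class of $k$ is not relatively compact.

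Now apply Theorem \ref{thm: structure}. In the Lie case, let $\bbX$ be the symmetric space of $L$. In the totally disconnected case, let $\bbX$ be a Cayley--Abels graph of $L$ (see \cite[Section 2]{CCMT}). In both cases $L$, and hence $G$, acts properly, cocompactly and isometrically on $\bbX$. The element $\partial\phi\in L$ acts as a $\phi$-equivariant isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm A}]
Part (1) is Proposition \ref{prop: index}. For (2), fix $o\in\bbX$ and $D$ such that $Go$ is $D$-dense. Let $I$ be the $\phi$-equivariant isometry of Theorem \ref{thm B}. For $x$ in a transversal of $H\backslash G$, choose $\Phi(x)\in G$ with
\[d_\bbX(\Phi(x)o,I(xo))\le D,\]
and extend equivariantly. The inequality then holds for all $x\in G$. The orbit map $G\to\bbX$ is a quasi-isometry that does not depend on $\phi$. So $\Phi$ is a quasi-isometry whose constants do not depend on $\phi$.
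\end{proof}

\section{Applications}\label{sec: applications}

\subsection{Graphs and translation lengths}

\begin{proof}[Proof of Corollary \ref{cor graphs}]
Here constants may depend on $X$. Compose the map of Theorem \ref{thm A} with fixed $G$-equivariant quasi-isometries $X^0\to G$ and $G\to X^0$, and send edges equivariantly to geodesics. This gives a uniform quasi-isometry $\Phi:X\to X$, and both upper bounds follow.

Any other $\phi$-equivariant cellular map $\Psi$ is at finite distance from $\Phi$. Fix $o\in X^0$. As in \eqref{eq: long edges}, for some $c=c(\Psi)$ and all $g\in G$,
\[|g|/\bdelta-c\le\Avg_x d_X(\Psi(xo),\Psi(xgo))\le\bdelta\,|g|\AD(\Psi).\]
Letting $|g|\to\infty$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor lengths}]
By equivariance, $\ell(\phi(h))=\lim\frac1nd(\Phi(1),\Phi(h^n))$. Apply Theorem \ref{thm A}(2).
\end{proof}

\subsection{Commensurators of manifolds}

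\begin{proof}[Proof of Corollary \ref{cor manifolds}]
The boundary of $G=\pi_1(M)$ is a sphere of dimension at least $2$, so $G$ is geometrically rigid. Fix a smooth triangulation of $M$ with ordered vertices, and let $X$ be the $1$-skeleton of its lift to $\widetilde M$. A homotopy equivalence between finite covers induces a virtual embedding $\phi$.

Take the map on $X^0$ given by Corollary \ref{cor graphs}, and extend it over each simplex by geodesic coning in the order of the vertices. The images of the vertices of a simplex are a uniformly bounded distance apart. As $\widetilde M$ is CAT(0), the extension is uniformly Lipschitz \cite[Lemma 8.1]{LKM}. It is $\phi$-equivariant, so it descends to a map in the given homotopy class.
\end{proof}

\subsection{Arithmeticity}

\begin{proof}[Proof of Corollary \ref{cor arithmetic}]
The group $G$ is geometrically rigid. Let $F$ be the finite kernel of its action on $Z$, and let $\Gamma\le\Lambda\le L$ be as in Section \ref{sec: proof}.

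The homomorphism $\Comm(G)\to\Lambda$ is injective. Indeed, if $\partial\phi=\mathrm{id}$, then $h\mapsto h\ii\phi(h)$ takes values in $F$. On the finite index subgroup centralizing $F$ it is a homomorphism, and $\phi$ is the identity on its kernel.

Thus $[\Lambda:\Gamma]=\infty$, and $L$ is not discrete. By the Hilbert--Smith conjecture $L$ is a Lie group, so it is not totally disconnected. By Theorem \ref{thm: structure}, it is a rank one simple Lie group. The uniform lattice $\Gamma=G/F$ has infinite index in its commensurator $\Lambda\le L$, so it is arithmetic by Margulis' criterion \cite[Chapter IX]{Mar}.
\end{proof}

\begin{thebibliography}{CCMT15}

\bibitem[Ada94]{Ada} S. Adams, \emph{Indecomposability of equivalence relations generated by word hyperbolic groups}, Topology 33 (1994).

\bibitem[BFS13]{BFS} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013).

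\bibitem[BP03]{BP} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).

\bibitem[Bow98]{Bow} B. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem[CCMT15]{CCMT} P.-E. Caprace, Y. Cornulier, N. Monod and R. Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).

\bibitem[Coo93]{Coo} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem[CDP90]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[Del95]{Del} T. Delzant, \emph{L'image d'un groupe dans un groupe hyperbolique}, Comment. Math. Helv. 70 (1995).

\bibitem[FW05]{FW} B. Farb and S. Weinberger, \emph{Hidden symmetries and arithmetic manifolds}, Contemp. Math. 387 (2005).

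\bibitem[Gro87]{Gro} M. Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Springer, 1987.

\bibitem[Hao24]{Hao} Y. Hao, \emph{Arithmeticity and geometrical commensurators}, arXiv:2412.07614.

\bibitem[KI40]{KI} Y. Kawada and K. It\^o, \emph{On the probability distribution on a compact group I}, Proc. Phys.-Math. Soc. Japan 22 (1940).

\bibitem[LKM26]{LKM} N. Lazarovich, S. Krishna M S and M. Mj, \emph{Average distortion of commensurators of hyperbolic groups}, arXiv:2606.27085.

\bibitem[Mac10]{Mac} J. Mackay, \emph{Spaces and groups with conformal dimension greater than one}, Duke Math. J. 153 (2010).

\bibitem[Mar91]{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MMS04]{MMS} I. Mineyev, N. Monod and Y. Shalom, \emph{Ideal bicombings for hyperbolic groups and applications}, Topology 43 (2004).

\bibitem[Mon06]{Mon} N. Monod, \emph{An invitation to bounded cohomology}, Proceedings of the ICM, Madrid, 2006.

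\bibitem[MZ55]{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem[Ope26a]{OAa} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026, github.com/openai/math.

\bibitem[Ope26b]{OAb} OpenAI, \emph{The Hilbert--Smith conjecture in every finite dimension}, preprint, September 2026, github.com/openai/math.

\bibitem[Par13]{Par} J. Pardon, \emph{The Hilbert--Smith conjecture for three-manifolds}, J. Amer. Math. Soc. 26 (2013).

\bibitem[Pau91]{Pau} F. Paulin, \emph{Outer automorphisms of hyperbolic groups and small actions on $\mathbb R$-trees}, in Arboreal group theory, Springer, 1991.

\bibitem[Sel97]{Sel} Z. Sela, \emph{Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank $1$ Lie groups II}, Geom. Funct. Anal. 7 (1997).

\bibitem[SW18]{SW} E. Stark and D. Woodhouse, \emph{Hyperbolic groups that are not commensurably coHopfian}, arXiv:1812.07799.

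\bibitem[Str77]{Str} R. Strebel, \emph{A remark on subgroups of infinite index in Poincar\'e duality groups}, Comment. Math. Helv. 52 (1977).

\bibitem[Swa96]{Swa} G. Swarup, \emph{On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).

\end{thebibliography}
\end{document}
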